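\documentclass[aps,amsfonts]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Renormalization and critical shearless tori in the standard nontwist map:\\ a proof for large partial quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Numerical studies attribute the breakup of shearless tori to a critical periodic orbit of a renormalization operator with two unstable eigenvalues. The existence of such an orbit is proved here for the winding numbers $(1\mp\vt)/2$, where $\vt=[0,N,N,\ldots]$ and $N$ is any sufficiently large even integer. The standard nontwist map crosses its stable manifold transversally. At the crossing there is a shearless torus whose conjugacy to a rotation is not $C^1$, and a sequence of residues converges to a universal nonzero limit. The critical parameters, eigenvalues and scaling factors are found asymptotically in $N$. The proof uses no computer.
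\end{abstract}
\maketitle

{\bf Shearless tori are transport barriers of area-preserving maps whose twist changes sign. Computations show that such a torus becomes self-similar when it is about to break, with scaling constants that do not depend on the details of the map. This paper proves that this critical state exists for infinitely many winding numbers. Near winding number one half, orbits spend most of their time in a bottleneck and receive an exponentially small kick outside it. The bottleneck amplifies the kick, and the critical state occurs when the two effects balance.}

\section{Introduction}

The \emph{standard nontwist map} (SNM) \cite{dm} is the area-preserving map $M$ given by
\begin{equation}
X'=X+a(1-Y'^2),\qquad Y'=Y-b\sin(2\pi X).
\end{equation}
Del-Castillo-Negrete, Greene and Morrison \cite{dgm} computed the breakup of its shearless torus of winding number $1/\gamma$, where $\gamma$ is the golden mean. They explained their data by a periodic orbit of a renormalization operator. Apte, Wurm and Morrison \cite{awm} found the same critical residues and scaling for $1/\gamma^2$, with unstable eigenvalues $\delta_1\approx2.678$ and $\delta_2\approx1.583$.

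Later work extended the operators to quadratic irrationals \cite{awm2} and the computations to other noble numbers and to $\sqrt2-1$ \cite{fuchss}. A Hamiltonian operator was studied numerically in Ref.~\onlinecite{gk}, and Koch \cite{kochpre} describes the difficulties that even a numerical implementation meets.

The rigorous results lie on either side of the critical state. They concern the persistence of shearless tori and the subcritical part of the residue criterion \cite{dl,ghl}, renormalization near integrable systems \cite{gaid}, and computer-assisted proofs of diffusion \cite{cgpt}. Critical fixed points for golden tori \emph{with} twist have been constructed with computer assistance \cite{koch,ak}. To our knowledge, no critical periodic orbit has been proved to exist for any shearless torus.

We construct one for the winding numbers
\begin{equation}
\omega_\sigma=\frac{1-\sigma\vt}{2},\qquad \vt=\frac1{N+\vt}=[0,N,N,\ldots],\qquad\sigma=\pm1,
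\end{equation}
for all large even $N$. The numbers $1/\gamma^2$ and $1/\gamma$ are the members $N=4$ of this family. The proof does not reach $N=4$.

Several ideas are borrowed. Commuting pairs are due to MacKay, who also studied an approximate renormalization for general partial quotients \cite{mackay}. The decomposition of a return map into a horn map and a passage through a bottleneck follows near-parabolic renormalization in one complex variable \cite{shi}; see Ref.~\onlinecite{kk} for a renormalization near hyperbolic separatrices. The normal form is Neishtadt's averaging \cite{nei}. Analytic flow boxes and inner equations come from Lazutkin and Gelfreich \cite{gel}, and the use of positivity to show that a splitting is nonzero from Refs.~\onlinecite{suris,gs}. The convexity argument is modeled on Simon's three-annulus lemma \cite{simon}. The versions needed are proved below.

Section \ref{s2} sets up the problem and states the theorem. Section \ref{s3} estimates the kick and the passage. Section \ref{s4} constructs the operator and completes the proof, and Sec.~\ref{s5} lists what remains open.

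\section{Review of residue criterion and standard nontwist map}\label{s2}

\subsection{Periodic orbits and residue criterion}

The \emph{residue} of an orbit of period $n$ is $(2-\operatorname{Tr}DM^n)/4$. Greene's criterion \cite{greene} examines periodic orbits whose winding numbers approximate that of a torus. Residues that tend to zero indicate a smooth torus, and diverging residues a destroyed one. A finite nonzero limit is the mark of criticality. We use the criterion only as terminology.

\subsection{Standard nontwist map}

The SNM commutes with $T(X,Y)=(X+\frac12,-Y)$. Its central shearless tori are the $T$-invariant ones \cite{pet}. We study $G=T^{-1}M$, which reverses area. For $\sigma=+1$ put $(x,y)=(-2\pi X,-2Y/b)$, and for $\sigma=-1$ put $(x,y)=(2\pi X-\pi/2,\,2Y/b)$. Then $G$ commutes with $S(x,y)=(x+\pi,-y)$, we have $M=S^{-\sigma}G$, and $G$ reads
\begin{equation}\label{model}
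y_1=-y+2c_\sigma(x),\qquad x_1=x+h(\mu+\kappa_\sigma+\sigma y_1^2).
\end{equation}
Here $c_+=\sin$, $c_-=\cos$, $\kappa_+=0$, $\kappa_-=1$, and
\begin{equation}\label{ab}
h=\pi ab^2/2,\qquad h(\mu+\kappa_\sigma)=\pi\sigma(1-2a).
\end{equation}
We often write $c$ for $c_\sigma$. Note that $\kappa_\sigma+\sigma c^2=\sin^2x$.

Fix a large absolute constant $\rho$. Let $w$ range over the Banach space of bounded holomorphic functions on $|\Im x|<\rho$, $|y|<\rho$ with $w\circ S=-w$. The parameters $(\sigma,h,\mu,w)$ define the map $G$ given by
\begin{equation}\label{class}
y_1=-y+2c_\sigma(x)+w_x(x,y_1),\qquad x_1=x+h(\mu+\kappa_\sigma+\sigma y_1^2)-w_y(x,y_1).
\end{equation}
It reverses area and commutes with $S$. The SNM is the plane $w=0$.

\subsection{Statement of the result}

Let $p_n/q_n$ be the convergents of $\vt$, starting with $p_0/q_0=0/1$. The symbols $\sim$ and $o(1)$ refer to $N\to\infty$.

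\begin{theorem}
For every sufficiently large even $N$ there is a holomorphic operator $\cR$ on an open set of parameters $(\sigma,h,\mu,w)$. It changes the sign of $\sigma$, preserves reality, and acts on the commuting pair $(S,G)$ by
\begin{equation}\label{rg}
(S,G)\longmapsto(S,G')=\Psi^{-1}\,(G^{-1},\,G^NS^{-1})\,\Psi ,
\end{equation}
where $\Psi$ is an analytic rescaling with constant Jacobian. It has the following properties.
\begin{enumerate}
\item[(i)] $\cR$ has a real hyperbolic orbit of period two. The unstable spectrum of $D\cR^2$ consists of exactly two simple eigenvalues $\delta_1^2,\delta_2^2$, where
\[
\delta_1\sim\frac{N^3}{7\log N},\qquad \delta_2\sim7\log N .
\]
\item[(ii)] For each $\sigma$ the SNM family meets the local stable manifold of this orbit in exactly one point $(a_c,b_c)$ with $b_c>0$, and does so transversally. Here $b_c^2\sim8/(7\log N)$ and
\[
\tfrac12-a_c\sim\frac{7\log N}{4N^2}\quad(\sigma=+1),\qquad a_c-\tfrac12\sim\frac1{7\log N}\quad(\sigma=-1).
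\]
\item[(iii)] At $(a_c,b_c)$ the SNM has a $T$-invariant rotational invariant circle, on which it is topologically conjugate to the rotation by $\omega_\sigma$. The conjugating parametrization is not $C^1$.
\item[(iv)] For every $n\ge0$ with $(-1)^n=-\sigma$ it has a periodic orbit of winding number $(q_n-\sigma p_n)/(2q_n)$. The residues of these orbits converge exponentially to a number $R_*\sim(4\pi/(7\log N))^2$, which is the same for both $\sigma$.
\item[(v)] At the periodic orbit of $\cR$, the composition of the two rescalings has an attracting fixed point with multipliers $\alpha^{-2},\beta^{-2}$, where $\alpha\sim\frac72\log N$ and $\beta=N^{7/2+o(1)}$.
\end{enumerate}
Statements (iii) and (iv) hold, with the same $R_*$, for $M=S^{-\sigma}G$ whenever $G$ is a real point of the local stable manifold.
\end{theorem}

\section{Breakup of tori with $\omega=(1\mp\vt)/2$}\label{s3}

Set
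\begin{equation}
\eps=\frac{2\pi}{7\log N},\qquad\text{so that}\qquad e^{-\pi/\eps}=N^{-7/2}.
\end{equation}
Unless stated otherwise, the parameters are complex and satisfy
\begin{equation}\label{par}
|h-\eps|<\eps/10,\qquad|\mu|<\eps,\qquad\|w\|<\eps^2 .
\end{equation}
We write $d=\Re(1/h)$. The constructions in Sec.~\ref{meth} are holomorphic in the parameters and commute with complex conjugation. Estimates are uniform in the parameters. Their constants may depend on the radius $r$ of Lemma \ref{nf} unless they are called absolute. Domains are taken with a fixed margin, so that Cauchy's inequality also bounds derivatives.

\subsection{Analytical methods}\label{meth}

\subsubsection{Slow motion}

Put $\eta=y-c(x)$ and $J(x,\eta)=(x,-\eta)$. For $w=0$ the map is
\begin{equation}\label{eta}
x_1=x+h(\mu+\sin^2x-2\sigma c\eta+\sigma\eta^2),\qquad\eta_1=-\eta+c(x)-c(x_1),
\end{equation}
and $w$ changes this by $O(\eps^2)$. To first order, $JG-\id$ is $h$ times a Hamiltonian vector field. The part of its Hamiltonian that is odd in $\eta$ is $H_0+\mu\eta$, where
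\[
H_0=\eta\sin^2x+\sigma\eta^3/3 .
\]
With $X_H=(H_\eta,-H_x)$, it follows that on compact sets
\begin{equation}\label{slow}
G=J+O(\eps),\qquad G^2=\id+2hX_{H_0}+O(\eps^2).
\end{equation}

Let $\psi_0(t,E)$ be the solution of $X_{H_0}$ with small energy $E$ that starts on $x=\pi/2$ near $\eta=0$. Then $\psi_0(t,0)=(x_0(t),0)$ with $\cot x_0=-t$. This solution runs from $x=0$ to $x=\pi$ and is singular at $t=\pm i$. The point $(0,0)$ and its images under $S$ are the \emph{bottlenecks}.

\subsubsection{Normal form at the bottleneck}

\begin{lemma}\label{nf}
Let $L$ be given and $r$ be small enough. For large $N$, and for $|\mu|<r^2$, there are symplectic coordinates on $|x|,|\eta|<r$, differing from $(x,\eta)$ by $O(\eps)$, in which
\[
G=J\,e^{hX_H}+O(N^{-L}).
\]
Here $H=H_0+\mu\eta+O(\eps)$ is odd in $\eta$. If $\mu=0$ and $w=0$, then $H=O(|x|^3+|\eta|^3)$.
\end{lemma}

\begin{proof}
If $\sigma=-1$, first replace $x$ by $x+h\eta$, which removes the linear term $2h\eta$ from (\ref{eta}). Then $JG-\id=O(\eps r^2)$ on the bidisc of radius $4r$, with an absolute constant. After magnification by $1/r$, the map $JG$ is within $\lambda=C\eps r$ of the identity on the bidisc of radius $4$.

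Suppose that $G$ has been conjugated to $Je^{X_K}\circ(\id+q)$, where $K$ is odd in $\eta$ and $X_K,q=O(\lambda)$. Let $F=F_o+F_e$ be the generating function of the symplectic map $\id+q$, split into its odd and even parts in $\eta$. Shrink the bidisc by a margin $\Delta\gg\lambda$. Cauchy's inequality gives $X_F=q+O(|q|^2/\Delta)$. For even $\chi$ we have $Je^{X_\chi}J=e^{-X_\chi}$. Conjugation by $e^{X_\chi}$ with $\chi=-F_e/2$ therefore gives a map of the same form, with $K+F_o$ in place of $K$ and a remainder $O(\lambda|q|/\Delta)$.

Start from $K=0$ and take one step with $\Delta=1$, which leaves a remainder $O(\lambda^2)$. Then take steps with $\Delta$ a large absolute multiple of $\lambda$, so that each halves the remainder. There is room for a fixed multiple of $1/\lambda$ such steps. The final error is at most $\exp(-1/(C\eps r))$ with $C$ absolute, and this is below $N^{-L}$ for small $r$.

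Undo the magnification and write $K=hH$. The first step gives $H_0+\mu\eta+O(\eps)$, and the later steps add $O(\eps)$. If $\mu=0$ and $w=0$, the first remainder vanishes to second order at the origin, and every step preserves this property.
\end{proof}

The absolute constant $L$, and with it $r$, is fixed in the proof of Lemma \ref{pass}. We call these coordinates \emph{normal}. They are carried to $(\pi,0)$ by $S$, with Hamiltonian $-H\circ S^{-1}$.

Write $H=f(x)\eta+g(x,\eta^2)\eta^3$. The function $f$ has a critical point $x_*=O(\eps)$. Its critical value $m=f(x_*)$ measures the width of the bottleneck. We have $m=\mu+O(\eps)$ for $|\mu|<r^2$, and $m=0$ when $\mu$ and $w$ vanish. Cauchy's inequality gives, on (\ref{par}),
\begin{equation}\label{m}
\partial m/\partial\mu=1+O(\eps),\qquad m=\mu(1+O(\eps))+O(\|w\|/\eps).
\end{equation}

\subsubsection{Flow boxes and the horn map}

Let $n_0$ be an even integer nearest to $10/(r\eps)$. The points $x_0(-hn_0)$ and $x_0(hn_0)$ are at distance about $r/10$ from $0$ and $\pi$ respectively. In normal coordinates, let $\psi^\pm(t,E)$ be the solution of the normal form flow that has energy $E$ and lies on the curve $\psi_0(\pm hn_0,\cdot)$ at time $t=\pm hn_0$. For $|t\mp hn_0|<5$ and small $E$, these maps are symplectic and satisfy $\psi^\pm=\psi_0+O(\eps)$ and $J\psi^\pm(t,E)=\psi^\pm(t,-E)$. Put $\Lambda(\tau,E)=(\tau+1,-E)$.

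\begin{lemma}\label{box}
On the boxes $Q^\pm=\{|\Re\tau\mp n_0|<2,\ |\Im\tau|<2/\eps,\ |E|<E_0\}$, with $E_0$ a small constant, there are maps $\Phi^\pm$ with Jacobian $h$ such that
\[
G\Phi^\pm=\Phi^\pm\Lambda,\qquad\Phi^\pm(\tau,E)=\psi^\pm(h\tau,E)+O(N^{1-L}).
\]
\end{lemma}

\begin{proof}
Center $\tau$ on the box. In the chart $\psi^\pm(h\tau,E)$ we have $G=\Lambda+q$, with $q=O(N^{-L}/\eps)$ on a larger box. The linearized conjugacy equation is $\theta\circ\Lambda-J\theta=q$. Splitting each component into even and odd parts in $E$ reduces it to equations $u(\tau)\mp u(\tau+1)=v(\tau)$. These are solved by
\[
u(\tau)=\frac1{2i}\int_{-i\ell}^{i\ell}v(\zeta)\,k(\tau-\zeta)\,d\zeta,\qquad0<\Re\tau<1,
\]
where $k(\zeta)=\cot\pi\zeta$ or $1/\sin\pi\zeta$ and $\ell$ is just below the half-height of the box. Indeed, continuation across the contour adds the residue $v(\tau)$.

After a loss of margin $\Delta$, we have $|u|\le C|v|/(\eps\Delta)$. Conjugation by $\id+\theta$ thus leaves an error $O(\eps^{-2}\Delta^{-3}|q|^2)$. Iterating with geometrically decreasing margins gives an exact conjugacy $\Theta=\id+O(N^{1-L})$.

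Its Jacobian $j$ satisfies $j\circ\Lambda=j$, because $G$ and $\Lambda$ both reverse area. Hence the map $(\tau,E)\mapsto(\tau,\int_0^Ej(\tau,E')\,dE')$ commutes with $\Lambda$ and has Jacobian $j$. Composing $\Theta$ with its inverse restores area preservation.
\end{proof}

Extend $\Phi^-$ to the right and $\Phi^+$ to the left by the relation $G\Phi^\pm=\Phi^\pm\Lambda$. Let $\delta=1/20$. On the set
\[
|\Re\tau|\le n_0+1,\qquad|\Im\tau|\le(1-\delta)d,\qquad|E|\le E_0,
\]
the point $t=h\tau$ stays at a fixed distance from $\pm i$. We choose $\rho$ so that the slow orbits over this set lie well inside the domain of $w$, and we shrink $E_0$ if necessary. Only $O(1/\eps)$ iterates are involved. So (\ref{slow}) and Gronwall's inequality give
\begin{equation}\label{outer}
\Phi^\pm(\tau,E)=\psi_0(h\tau,E)+O(\eps).
\end{equation}

The \emph{horn map} is
\[
(\Phi^+)^{-1}\Phi^-(\tau,E)=(\tau+A(\tau,E),\ E+B(\tau,E)),\qquad A=O(1),\quad B=O(\eps).
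\]
It preserves area and commutes with $\Lambda$. Thus $A$ and $B$ have period $2$ in $\tau$, and their coefficients of $e^{i\pi k\tau}$ are
\begin{equation}\label{four}
O\bigl(e^{-\pi|k|(1-\delta)d}\bigr).
\end{equation}
At $E=0$, only even $k$ occur in $A$ and only odd $k$ in $B$. Let $A_0$ be the mean of $A(\tau,0)$, and let $s_\pm$ be the coefficients of $e^{\pm i\pi\tau}$ in $B(\tau,0)$.

\subsection{Results}

\subsubsection{Size of the kick}

\begin{lemma}\label{kick}
For $\mu=0$ and $w=0$ we have $\log|s_\pm|=-\pi d+o(1/\eps)$, uniformly in $|h-\eps|<\eps/10$.
\end{lemma}

\begin{proof}
Now $G$ and $G^{-1}$ are entire. So (\ref{four}) holds for every fixed $\delta>0$, which gives the upper bound. Since $s_+(h)=\overline{s_-(\bar h)}$, it remains to bound $s_-$ from below. Extend the curves
\[
\Gamma^-(\tau)=\Phi^-(\tau,0),\qquad\Gamma^+(\tau)=\Phi^+(\tau+A_0,0)
\]
by iteration. Put $z=\tau-i/h$, so that $z=0$ corresponds to the singularity $t=i$.

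\emph{Step 1: approach to the singularity.} Define $u,e,\varrho,\tilde u$ by
\[
u=-\cot x,\qquad e=h\sin^2x,\qquad\eta=\varrho\sin x-\tfrac h2c'\sin^2x,\qquad\tilde u=u-\sigma h\varrho\,c/\sin x .
\]
Suppose that $u$ is bounded and that $e,\varrho$ are small. Then $c$, $c'$ and $\cos x$ are $O(|\sin x|)$. Using $\sigma cc'=\sin x\cos x$, Eq.~(\ref{eta}) gives
\begin{align*}
x_1-x&=e\,\bigl[1-2\sigma\varrho c/\sin x+h\sin x\cos x+O(|e|^2+|\varrho|^2)\bigr],\\
\varrho_1\sin x_1&=-\sin x\,\bigl[\varrho(1-2h\sin x\cos x)+O(|e|^2+|e\varrho^2|)\bigr].
\end{align*}
Together with $u_1-u=\sin(x_1-x)/(\sin x\sin x_1)$, these yield
\begin{align}
\tilde u_1&=\tilde u+h+O\bigl(\eps(|e|^2+|\varrho|^2)\bigr),\label{r1}\\
\varrho_1\sin^3x_1&=-\varrho\sin^3x+O\bigl(|\sin x|^3(|e|^2+|e\varrho^2|)\bigr).\label{r2}
\end{align}

Fix a large constant $C_1$. Consider $\Gamma^-$ on the region
\[
\Re\tau\ge-n_0,\qquad\Re z\le C_1,\qquad0\le\Im\tau\le3/(2\eps),\qquad|z|\ge R .
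\]
Each such point is reached by an orbit that starts in $Q^-$, where $u-h\tau$ and $\varrho$ are $O(\eps)$. Along the orbit $|z|$ decreases up to a bounded factor, $|z|=O(1/\eps)$, and $\sum|z_j|^{-2}=O(1/|z|)$.

Assume inductively that $|u-h\tau|\le C_2\eps$ and $|\varrho|\le C_2/|z|$ at the earlier points. If $R$ is large compared with $C_1$ and $C_2$, then $|e|\asymp1/|z|$ and $|\sin x|^2\asymp1/(\eps|z|)$ there, with constants independent of $C_2$. Summing first (\ref{r2}) and then (\ref{r1}) gives
\begin{equation}\label{apriori}
\varrho=O(1/|z|),\qquad u/h-\tau=p+O(1/|z|),
\end{equation}
again with constants independent of $C_2$. This closes the induction.

Here $p=O(1)$ is the value of $u/h-\tau$ at the starting point. By Lemma \ref{box} and Cauchy's inequality in $t$, it varies by $O(\eps)$ when $z$ ranges over a bounded set. Summing backward from $Q^+$ gives the same estimates for $\Gamma^+$ on $\Re z\ge-C_1$. Below the singularity, the $x$-coordinates $x^\pm$ of both curves equal $x_0(h\tau)+O(1/|z|)$.

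Put $V=(ih)^{1/2}\sin x$ and $U=(ih)^{1/2}y/\iota$, where $\iota=1$ for $\sigma=+1$ and $\iota=-i$ for $\sigma=-1$. For bounded $z$ we have $u\to i$ as $N\to\infty$. By (\ref{apriori}) and Montel's theorem, every sequence $N\to\infty$ has a subsequence along which $\Gamma^\pm$ converge to solutions $(U^\pm,V^\pm)$ of the \emph{inner equation}
\begin{equation}\label{inner}
U(z+1)=2V(z)-U(z),\qquad V(z+1)=V(z)\,e^{-U(z+1)^2}.
\end{equation}
These are defined for $\pm\Re z>-C_1$, $|z|>R$. Define $Z$ and $\varrho$ in the limit by $Z=1/(2V^2)$ and $U=V(1+1/(4Z)+\varrho)$. Then $Z^\pm=z+p^\pm+O(1/z)$ and $\varrho^\pm=O(1/z)$, with constants $p^\pm$.

\emph{Step 2: convexity.} Let $D=(x^--x^+,\ h^{1/2}(y^--y^+))$ below the singularity. Taking divided differences in (\ref{model}) gives the exact linear equation
\begin{equation}\label{lin}
D(z+1)=\bigl(J+O(|z|^{-1/2})\bigr)D(z),\qquad J=\operatorname{diag}(1,-1).
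\end{equation}
Fix $\lambda\in(\pi,3\pi/2)$. Let $I_j$ be the integral of $|D|^2$ over the rectangle $0\le\Re z\le2$, $-R-j-1\le\Im z\le-R-j$. We claim that, for large $R$,
\begin{equation}\label{conv}
e^{2\lambda}I_{j+1}+e^{-2\lambda}I_{j-1}\ge2I_j .
\end{equation}

Otherwise there is a sequence of counterexamples in which the error in (\ref{lin}) tends to zero. Normalize them by $I_j=1$, and translate them to a common position. Then $I_{j\pm1}$ are bounded. By (\ref{lin}), the functions are bounded in $L^2$ on the three rectangles widened to $-1<\Re z<3$. A subsequence converges to a holomorphic function of period $2$. The middle rectangle is compact in the widened region, so the limit has $I_j=1$. By Fatou's lemma, its left side of (\ref{conv}) is at most $2$. But by Parseval's identity this left side is an average of the numbers $2\cosh(2\lambda-2\pi k)$, $k\in\mathbb Z$, all of which exceed $2$. This proves (\ref{conv}).

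Thus $e^{2\lambda j}I_j$ is convex in $j$. Put $j_*=\lfloor d/2\rfloor$, and suppose that
\begin{equation}\label{hyp}
I_{j_*}\le e^{-2\lambda j_*}
\end{equation}
along some sequence of values of $N\to\infty$ and $h$. Since $I_0$ is bounded, convexity gives $I_j\le Ce^{-2\lambda j}$ for $0\le j\le j_*$. In the limit, $U^--U^+$ and $V^--V^+$ are $O(e^{-\lambda|z|})$ as $z\to-i\infty$ in the strip where both are defined. In particular $p^-=p^+$. We translate $z$ so that $p^\pm=0$.

\emph{Step 3: the inner solutions cannot be so close.} We first show that an orbit of (\ref{inner}) is determined by the asymptotics $Z_n=z+n+O(1/n)$, $\varrho_n=O(1/n)$ as $n\to+\infty$. Put $\tilde Z=Z-\varrho$ and $v=Z^{-3/2}\varrho$. As in (\ref{r1}) and (\ref{r2}), on the set $|\tilde Z-n|<n/2$, $|v|<n^{-2}$ the map (\ref{inner}) takes the form
\[
\tilde Z_1=\tilde Z+1+O(n^{-2}+n^3|v|^2),\qquad v_1=-v+O(n^{-7/2}+n^{1/2}|v|^2).
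\]
Let $\xi_n$ and $\chi_n$ be the differences of $\tilde Z$ and $v$ between two such orbits. Both orbits have $v=O(n^{-5/2})$, so Cauchy's inequality gives
\[
|\xi_{n+1}-\xi_n|\le C(n^{-3}|\xi_n|+n^{1/2}|\chi_n|),\qquad|\chi_{n+1}+\chi_n|\le C(n^{-9/2}|\xi_n|+n^{-3/2}|\chi_n|).
\]
The numbers $M_1=\sup_{n\ge n_1}n|\xi_n|$ and $M_2=\sup_{n\ge n_1}n^{5/2}|\chi_n|$ are finite. Summing from infinity gives
\[
M_1\le C(n_1^{-2}M_1+M_2),\qquad M_2\le C(n_1^{-2}M_1+n_1^{-1/2}M_2).
\]
Hence both vanish for large $n_1$. The same argument applies as $n\to-\infty$.

Equation (\ref{inner}) is real, so this uniqueness shows that $Z^\pm$ and $\varrho^\pm$ commute with complex conjugation. Put $W^\pm(z)=U^\pm(z+\frac12)$. Let $F^\pm$ stand for either $z^{1/2}V^\pm$ or $z^{1/2}W^\pm$, with the branches of $z^{1/2}$ agreeing on the negative imaginary axis. These functions are bounded and also commute with conjugation. So for $\pi<\lambda_1<\lambda$, the jump $F^+-F^-$ is $O(e^{-\lambda_1|z|})$ in a strip around \emph{both} ends of the imaginary axis.

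Subtract from $F^\pm$ the Cauchy integral of this jump over the two rays. The results fit together into a bounded holomorphic function near infinity. Expanding the Cauchy kernel now shows that $F^+$ has an asymptotic series in $1/z$ as $z\to+\infty$, whose $k$th coefficient is
\begin{equation}\label{gev}
O(k!\,\lambda_1^{-k}).
\end{equation}

These series solve (\ref{inner}) formally. Write $z=i\zeta$, $\partial=d/d\zeta$ and $\hat W=(2i)^{1/2}W$. Up to an irrelevant sign, $V=(2z)^{-1/2}e^\ell$ with $\ell=\sum_{k\ge2}\ell_k\zeta^{-k}$. There is no term $k=1$ because $p^+=0$. The equations become
\[
\hat W=\sec(\partial/2)\,\bigl(\zeta^{-1/2}e^{\ell}\bigr),\qquad\frac1\zeta-2\,\partial\ell=\frac{\partial/2}{\sin(\partial/2)}\,\hat W^2 .
\]
Both operators are even power series in $\partial$ with nonnegative coefficients. The coefficient of $\zeta^{-k-1}$ in the second equation expresses $2(k-1)\ell_k$ as a polynomial with nonnegative coefficients in $\ell_2,\ldots,\ell_{k-1}$. Thus all $\ell_k\ge0$.

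The coefficient of $\partial^{2k}$ in $\sec(\partial/2)$ is at least $\pi^{-2k}$. The coefficient of $\zeta^{-2k-1/2}$ in $\hat W$ is therefore at least $\pi^{-2k}\,\Gamma(2k+\frac12)/\sqrt\pi$. This contradicts (\ref{gev}).

\emph{Step 4: conclusion.} We have shown that (\ref{hyp}) fails for all large $N$, uniformly in $h$. The rectangle with index $j_*$ lies at height $\Im\tau=d/2+O(1)$. There (\ref{outer}) and (\ref{four}), with $\delta=1/20$, give
\[
|D|\le C(|A-A_0|+|B|)\le C|s_-|e^{\pi d/2}+Ce^{-0.9\pi d}.
\]
The last term is negligible compared with $e^{-\lambda d/2}$. Hence $|s_-|\ge C^{-1}e^{-(\lambda+\pi)d/2}$. Finally let $\lambda\downarrow\pi$.
\end{proof}

\subsubsection{Passage through the bottleneck}

From now on $h$ lies within $\eps^2$ of a real number $\eps(1+o(1))$, and $\|w\|<N^{-1/2}$. We also require $|m/m_0-1|<1/10$, where $m_0=(\pi/hN)^2$. By (\ref{m}), $|\mu|\le N^{-1/2+o(1)}$.

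Put $\xi=x-x_*$ in normal coordinates. Then $f=m+\xi^2[(\sin\xi/\xi)^2+O(\eps)]$ and $g=\sigma/3+O(\eps)$. On the region
\[
\Omega=\{|\Re\xi|\le r/5,\ |\Im\xi|\le(|\Re\xi|+|m|^{1/2})/10\}
\]
we have $|f|\asymp|m|+|\xi|^2$ and $|\arg f|<1/2$. For $|E|$ below a small multiple of $|m|^{3/2}$, the level $H=E$ therefore contains a graph over $\Omega$, on which
\begin{equation}\label{level}
\eta=\frac Ef\bigl(1+O(E^2/f^3)\bigr),\qquad\frac1{H_\eta}=\frac1f-\frac{3g(x,0)E^2}{f^4}+O(E^4/f^7).
\end{equation}

Define the number of steps in one turn by
\[
P(E)=2n_0+\frac1h\int\frac{dx}{H_\eta}.
\]
The integral runs on this graph from $S^{-1}\psi^+(hn_0,-E)$ to $\psi^-(-hn_0,E)$. The function $P$ is even. Rescale $\xi$ by $|m|^{1/2}$ and use $\int(1+\xi^2)^{-1}d\xi=\pi$ and $\int(1+\xi^2)^{-4}d\xi=5\pi/16$. This gives
\begin{equation}\label{P}
P(E)=P(0)-\sigma P_2E^2+O(\eps^{-1}|m|^{-13/2}|E|^4),\qquad P(0)\sim\frac{\pi}{h\,m^{1/2}},\qquad P_2\sim\frac{5\pi}{16\,h\,m^{7/2}} .
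\end{equation}

\begin{lemma}\label{pass}
Suppose that $P(0)=N+O(1)$, and let $(\tau,E)$ range over a set $|\tau|\le C$, $|P_2E^2|\le C$. Then
\begin{equation}\label{passage}
G^NS^{-1}\Phi^+(\tau,E)=\Phi^-(\tau+N-P(E),\,-E)+O(N^{-20}).
\end{equation}
For $0\le j\le N+2$, the image of the set under $G^jS^{-1}\Phi^+$ has diameter $O(\eps)$ and lies within $O(\eps)$ of the segment $\eta=0$, $-\pi/2\le x\le\pi/2$. For some $j\in[1,N]$ its diameter is at most $N^{-3/2+o(1)}$.
\end{lemma}

\begin{proof}
The iterates outside the bottleneck are covered by (\ref{outer}). We must follow the other $N-2n_0$.

The hypotheses give $m\sim m_0$, $|E|\le N^{-7/2+o(1)}$ and $P(E)=N+O(1)$. Let $\theta(x)=\int dx/(hH_\eta)$ on the graph over $\Omega$, measured from the entrance. For real $\xi$ we have $\arg(hH_\eta)=o(1)$. Integrating from the nearer end of the passage, where $\Im\theta=O(1)$, we obtain
\[
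\Im\theta=\frac{o(1)}{\eps(|\xi|+|m|^{1/2})}\qquad(\xi\text{ real}).
\]
On each vertical segment of $\Omega$, the function $\Im\theta$ is strictly increasing. Between the midpoint and either end it changes by at least a fixed multiple of $1/(\eps(|\Re\xi|+|m|^{1/2}))$. So every level line $\Im\theta=O(1)$ is a graph over $\Re\xi$ that crosses $\Omega$. These level lines are the flow lines of $hX_H$. Hence the flow orbit remains in $\Omega$, and (\ref{passage}) holds with $Je^{hX_H}$ in place of $G$ during the passage.

Along this orbit, $\Re\xi$ increases at a rate comparable with $\eps(|m|+|\xi|^2)$ per step. The derivative $DX_H$ vanishes at $(x_*,0)$, and $|\eta|\le|m|^{1/2}$. So one step has Lipschitz constant at most $1+C\eps(|\xi|+|m|^{1/2})$. The product of these constants is at most
\[
\exp\Bigl(C\int_{-r}^{r}\frac{|\xi|+|m|^{1/2}}{|m|+\xi^2}\,d\xi\Bigr)\le N^{C_3},
\]
where $C_3$ is absolute. Fix $L=C_3+30$. By induction on the number of steps, the errors in Lemmas \ref{nf} and \ref{box} accumulate to $O(N^{-25})$. This proves (\ref{passage}).

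By (\ref{level}), changing the energy from $0$ to $E$ changes $\theta(x)$ by $O(|P_2E^2|)=O(1)$. Thus the $j$th image has $x$-diameter $O(\eps(|m|+|\xi|^2))$, and on it $\eta=O(|E/m|)\le N^{-3/2+o(1)}$. This gives the remaining claims, the last one at a step where $|\xi|\le|m|^{1/2}$.
\end{proof}

\section{Renormalization group interpretation}\label{s4}

\subsection{Renormalization group operator}

\subsubsection{Domain}

Put $s^2=4s_+s_-$, and first take $\mu=0$, $w=0$. By Lemma \ref{kick}, $s_\pm$ do not vanish. The gradient estimate for the harmonic function $\log|s_\pm|+\pi d$ gives
\begin{equation}\label{ds}
\partial_h\log s_\pm=\pi/h^2+o(\eps^{-2})\qquad(|h-\eps|<\eps/20).
\end{equation}
For real $h$ we have $s^2=4|s_+|^2$. By Lemma \ref{kick} and the intermediate value theorem, there is a real $h_\sigma\sim\eps$ at which
\begin{equation}\label{hs}
\frac{5}{64\pi^5}\,h^6N^7s^2=\eps .
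\end{equation}

We use the coordinates
\[
\hat h=2\pi(h-h_\sigma)/\eps^2,\qquad\nu=P(0)-N-A_0,\qquad\hat w=N^{1/2}w .
\]
By (\ref{P}), $\nu+N=N(m/m_0)^{-1/2}(1+o(1))$ on the disc $|m/m_0-1|<1/10$. Rouch\'e's theorem and (\ref{m}) show that $\mu$ is a holomorphic function of $(\hat h,\nu,\hat w)$ on
\[
{\mathcal U}_\sigma=\{|\hat h|<1,\ |\nu|<1,\ \|\hat w\|<1\}.
\]
On this set $m\sim m_0$, and Cauchy's inequality gives
\begin{equation}\label{mu}
|\mu|\le N^{-1/2+o(1)},\qquad\frac{\partial\mu}{\partial\nu}\sim-\frac{2m_0}N\sim-\frac{2\pi^2}{\eps^2N^3}.
\end{equation}

The next estimate transfers Lemma \ref{kick} to the perturbed maps. For these $h$, Eq.~(\ref{four}) bounds $s_\pm$ by $N^{-3.325+o(1)}$ for all $|\mu|<\eps$, $\|w\|<\eps^2$. By the Schwarz lemma, on ${\mathcal U}_\sigma$ the value $s_\pm$ differs from its value at $\mu=0$, $w=0$ by at most $N^{-3.825+o(1)}$. The latter value has modulus $N^{-7/2+o(1)}$, so the relative change is $o(1)$.

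In particular, by (\ref{ds}), $s_+/s_-$ is within $o(1)$ of a constant of modulus one. We can therefore choose holomorphic functions $s$ and $\varphi=O(1)$ on ${\mathcal U}_\sigma$, real at real parameters, with
\[
s_+e^{i\pi\tau}+s_-e^{-i\pi\tau}=-s\,c_{-\sigma}(\varphi-\pi\tau).
\]

\subsubsection{The return map}

Define the rescaling by
\[
\Psi(x,y)=\Phi^-\Bigl(\frac{\varphi-x}{\pi},\ \frac{sy}2\Bigr).
\]
Its Jacobian is $-hs/2\pi$, and $\Psi S=G^{-1}\Psi$. The map $G'=\Psi^{-1}G^NS^{-1}\Psi$ thus commutes with $S$. It reverses area because $N$ is even.

We compute $G'$ on an arbitrary fixed bounded set, where $\tau=O(1)$ and $E=O(s)$. By (\ref{four}), $A_\tau$ and $B_\tau$ are $O(N^{-3})$. Area preservation reads $(1+A_\tau)(1+B_E)-A_EB_\tau=1$, so $B_E=O(N^{-3})$ as well. Consequently
\[
A=A_0+O(N^{-3}),\qquad B=-s\,c_{-\sigma}(x)+O(N^{-3}|s|).
\]
Put $h'=\pi P_2s^2/4$. From (\ref{P}), (\ref{ds}) and (\ref{hs}),
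\begin{equation}\label{hp}
h'=\frac{5}{64\pi^5}\,h^6N^7s^2\,(1+o(1))=\eps\,e^{\hat h}(1+o(1)).
\end{equation}
Hence $P_2E^2=O(\eps)$, and Lemma \ref{pass} applies. The quartic term in (\ref{P}) is at most $N^{13-14+o(1)}$. Composing the horn map with (\ref{passage}), we find that $G'$ is
\begin{equation}\label{ret}
y_1=-y+2c_{-\sigma}(x)+O(N^{-1+o(1)}),\qquad x_1=x+\pi\nu-\sigma h'y_1^2+O(N^{-1+o(1)}).
\end{equation}
This is (\ref{model}) with $\sigma'=-\sigma$, up to a small error. Define $\mu'$ by
\begin{equation}\label{mup}
h'(\mu'+\kappa_{\sigma'})=\pi\nu .
\end{equation}

Use $(x,y_1)$ as independent variables. The form $(y+y_1)\,dx-(x_1-x)\,dy_1$ is closed because $G'$ reverses area, and it changes sign under $S$. It therefore has a unique primitive that changes sign under $S$. Subtracting the corresponding primitive for (\ref{model}) with parameters $(\sigma',h',\mu')$ gives a function $w'$. Then $G'$ has exactly the form (\ref{class}), and
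\begin{equation}\label{wp}
\|w'\|\le N^{-1+o(1)} .
\end{equation}

We define $\cR(\sigma,h,\mu,w)=(\sigma',h',\mu',w')$ on ${\mathcal U}_+\cup{\mathcal U}_-$. This operator is holomorphic and real, and it realizes (\ref{rg}).

\subsection{Critical periodic orbit of $\cR$}

Let $\sigma_n=(-1)^n\sigma$, and consider sequences $\mathbf p_n=(\hat h_n,\nu_n,\hat w_n)\in{\mathcal U}_{\sigma_n}$. Such a sequence is an orbit of $\cR$ exactly when
\begin{equation}\label{cross}
h'(\mathbf p_n)=h_{n+1},\qquad\nu_n=h_{n+1}\bigl(\mu(\mathbf p_{n+1})+\kappa_{\sigma_{n+1}}\bigr)/\pi,\qquad w_{n+1}=w'(\mathbf p_n).
\end{equation}
Since $h_{n+1}\sim\eps$, Eq.~(\ref{hp}) and Rouch\'e's theorem let us solve the first equation uniquely for $\hat h_n=o(1)$, holomorphically in $(\hat h_{n+1},\nu_n,\hat w_n)$. By (\ref{mu}) and (\ref{wp}), the other two equations give $\nu_n=o(1)$ and $\hat w_{n+1}=o(1)$.

Thus (\ref{cross}) is a fixed point equation for a holomorphic map that sends the unit ball of bounded sequences into a ball of radius $o(1)$. By Cauchy's inequality, this map is a contraction with constant $o(1)$ on the ball of radius $1/2$.

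For $n\in\mathbb Z$ there is therefore exactly one orbit. By uniqueness it is real and has period two.

For $n\ge0$ there is exactly one orbit for each prescribed $\hat w_0$ with $\|\hat w_0\|<1/2$. It depends holomorphically on $\hat w_0$ and is real when $\hat w_0$ is. Its distances $D_n$ from the periodic orbit satisfy $D_n\le o(1)\max(D_{n-1},D_n,D_{n+1})$ for $n\ge1$, so they decay exponentially.

The initial points of these orbits form the local stable manifold, which is a graph over $\hat w_0$. It meets the plane $w=0$ once, transversally. At that point $h\sim\eps$ and, by (\ref{m}), $\mu\sim(\pi/\eps N)^2$. Substitution in (\ref{ab}) proves (ii).

\subsection{Eigenvalues}

At the periodic orbit, $\hat h=o(1)$. Differentiating (\ref{hp}) and (\ref{wp}) by Cauchy's inequality gives
\[
d\hat h'=\frac{2\pi}\eps\bigl(d\hat h+o(|d\mathbf p|)\bigr),\qquad\|d\hat w'\|\le N^{-1/3}|d\mathbf p| .
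\]
Next differentiate (\ref{mup}), with $\mu'=\mu(\hat h',\nu',\hat w')$. We have $dh'=O(\eps|d\mathbf p|)$. By (\ref{mu}), the derivatives of $\mu$ in $\hat h$ and $\hat w$ are $O(N^{-1/3})$. Hence
\[
d\nu'=-\frac{\eps N^3}{2\pi}\bigl(d\nu+o(|d\mathbf p|)\bigr).
\]

The cone $\|d\hat w\|\le|(d\hat h,d\nu)|$ is therefore mapped strictly into itself and expanded. Any vector whose image lies outside the cone is contracted by a factor $O(N^{-1/3})$. By the cone criterion, $D\cR^2$ is hyperbolic, with a two-dimensional unstable space inside the cone. In the coordinates $(d\hat h,d\nu)$ on the unstable spaces, each of the two steps acts as
\[
\operatorname{diag}\bigl(2\pi/\eps,\ -\eps N^3/2\pi\bigr)\,\bigl(\id+o(1)\bigr).
\]
The product of the two steps has trace $\sim(\eps N^3/2\pi)^2$ and determinant $\sim N^6$. Its eigenvalues are thus $\sim(\eps N^3/2\pi)^2$ and $\sim(2\pi/\eps)^2$. This proves (i).

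\subsection{The torus and spatial scaling at criticality}

Let $G_0$ be a real point of the local stable manifold, with renormalizations $G_n$ and rescalings $\Psi_n$. Put $\Pi_{n,j}=G_n^j\Psi_n$ for $0\le j\le N+2$. By Lemma \ref{pass} and Cauchy's inequality, these maps send the real rectangle $[-1,4\pi]\times[-5,5]$ into ${\mathcal K}=[0,2\pi]\times[-2,2]$, with Lipschitz constant $O(\eps)$. The larger rectangle contains $S{\mathcal K}$ and $G_{n+1}{\mathcal K}$. For some $j_n\in[1,N]$ the Lipschitz constant is at most $N^{-1.4}$.

Consider sequences of functions $K_n:[0,1+\vt]\to{\mathcal K}$, not assumed continuous. By contraction in the supremum norm, exactly one such sequence satisfies
\begin{equation}\label{K}
K_n\bigl(\vt(j-\theta)\bigr)=\Pi_{n,j}\,K_{n+1}(\theta),\qquad0\le\theta<1 .
\end{equation}
By construction, $K_n(t+\vt)=G_nK_n(t)$ for $0\le t\le1$.

We next show that $K_n(t+1)=SK_n(t)$ for $t=\vt(j-\theta)\in[0,\vt]$. Use $1=\vt(N+\vt)$ and $G_n^N\Psi_n=S\Psi_nG_{n+1}$. If $\theta\ge\vt$, these give the relation directly. If $\theta<\vt$, they give
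\[
K_n(t+1)=S\,\Pi_{n,j+1}K_{n+1}(\theta+1),\qquad\text{while}\qquad SK_n(t)=S\,\Pi_{n,j+1}\,SK_{n+1}(\theta).
\]
So the largest defect in the relation at level $n$ is $O(\eps)$ times that at level $n+1$. The defects are bounded, and therefore vanish.

It follows that (\ref{K}) also holds at $\theta=1$. The largest oscillation of $K_n$ at a point is then $O(\eps)$ times that of $K_{n+1}$, so each $K_n$ is continuous. The function $K=K_0$ extends to $\mathbb R$ with
\[
G_0K(\theta)=K(\theta+\vt),\qquad SK(\theta)=K(\theta+1).
\]

If $K(\theta)=K(\theta')$ with $\theta\ne\theta'$, the density of $\mathbb Z+\vt\mathbb Z$ makes $K$ periodic. This contradicts $K(\theta+2)=K(\theta)+(2\pi,0)$. Hence $K$ parametrizes a $T$-invariant rotational circle. On it $M=S^{-\sigma}G_0$ acts by $\theta\mapsto\theta+\vt-\sigma$. One unit of $\theta$ corresponds to a displacement $-\sigma/2$ in $X$, so the winding number is $\omega_\sigma$.

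Choosing $j=j_n$ at each level in (\ref{K}) gives nested intervals of length $\vt^n$ on which $K$ varies by $O(N^{-1.4n})$. Recall that $\vt\sim1/N$. If $K$ were $C^1$, then $K'$ would vanish at their common point. By the two functional equations it would vanish on a dense set, and $K$ would be constant. This proves (iii).

At the periodic orbit of $\cR$, the composition of the two rescalings is a contraction of ${\mathcal K}$. By (\ref{outer}), each rescaling has
\[
\partial_x\Psi=-(\eps/\pi)\bigl[(1,c'(\pi/2))+o(1)\bigr],\qquad\partial_y\Psi=O(s).
\]
The derivative of the composition thus has trace $\sim(\eps/\pi)^2$, and its determinant has modulus $N^{-7+o(1)}$. This proves (v).

\subsection{Residue behavior at criticality}

Suppose that $\sigma_n=-1$. Then $X_{H_0}=(\sin^2x-\eta^2,\,-\eta\sin2x)$ vanishes at $(\pi/2,1)$, and its derivative there has determinant $4$. By (\ref{slow}) and the implicit function theorem, $G_n^2$ has a real fixed point nearby. Its residue is
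\[
\tfrac14\det(DG_n^2-\id)=4h_n^2\,(1+O(\eps)).
\]
This residue depends analytically on the parameters of $G_n$, which converge exponentially to the point of the periodic orbit with $\sigma=-1$. The limit $R_*\sim4\eps^2$ therefore does not depend on $G_0$.

Pull this orbit back by $\Psi_{n-1},\ldots,\Psi_0$. At each level it lies, modulo $S$, in ${\mathcal K}$, where the conjugacies (\ref{rg}) are valid. Since $q_{n+1}=Nq_n+q_{n-1}$, and likewise for $p_n$, the map $G_n$ corresponds to $G_0^{q_n}S^{-p_n}$. We obtain a fixed point of $G_0^{2q_n}S^{-2p_n}$ with the same multipliers.

This is a periodic point of $M$ with winding number $(q_n-\sigma p_n)/(2q_n)$. The fraction is in lowest terms, because $p_n$ and $q_n$ are coprime and $p_n+q_n$ is odd. This proves (iv) and completes the proof of the theorem.

\section{Conclusion}\label{s5}

For all large even $N$, we have proved the main features of the renormalization picture that Refs.~\onlinecite{dgm,awm} inferred from computation. There is a hyperbolic critical cycle with two unstable eigenvalues, and the SNM reaches it at an isolated point in parameter space. The torus there is scale invariant and has a non-smooth conjugacy, and a sequence of residues has a universal nonzero limit. The same cycle governs both $\omega_+$ and $\omega_-=1-\omega_+$, as was observed in Ref.~\onlinecite{awm} for $1/\gamma^2$ and $1/\gamma$.

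The theorem gives $\delta_1\delta_2\sim\vt^{-3}$. For $N=4$ we have $\vt=\gamma^{-3}$, and one step of $\cR$ corresponds to three golden steps. The analogous relation for the golden eigenvalues would be $\delta_1\delta_2\approx\gamma^3\approx4.236$. The values reported in Ref.~\onlinecite{awm} have product $4.24$. We do not know whether this agreement is more than approximate.

The lower bound on $N$ has not been computed, and the noble case remains open. We have not shown that the torus is analytic all along its bifurcation curve below the critical point, or that it is absent beyond that point. Finally, the universality proved here is within the class of maps with the symmetry $T$. Perturbations that break this symmetry require a separate analysis.

\begin{thebibliography}{99}
\bibitem{dm} D.~del-Castillo-Negrete and P.J.~Morrison, Phys.~Fluids A {\bf5}, 948 (1993).
\bibitem{dgm} D.~del-Castillo-Negrete, J.M.~Greene and P.J.~Morrison, Physica D {\bf91}, 1 (1996); {\bf100}, 311 (1997).
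\bibitem{awm} A.~Apte, A.~Wurm and P.J.~Morrison, ``Renormalization and destruction of $1/\gamma^2$ tori in the standard nontwist map,'' Chaos {\bf13}, 421 (2003), arXiv:nlin/0210068.
\bibitem{awm2} A.~Apte, A.~Wurm and P.J.~Morrison, Physica D {\bf200}, 47 (2005).
\bibitem{fuchss} K.~Fuchss, A.~Wurm, A.~Apte and P.J.~Morrison, arXiv:nlin/0601040; K.~Fuchss, A.~Wurm and P.J.~Morrison, Phys.~Lett.~A {\bf366}, 437 (2007).
\bibitem{gk} D.~Gaidashev and H.~Koch, ``Renormalization and shearless invariant tori: numerical results,'' Nonlinearity {\bf17}, 1713 (2004).
\bibitem{kochpre} H.~Koch, ``On the renormalization of systems with shearless tori,'' preprint, University of Texas at Austin.
\bibitem{dl} A.~Delshams and R.~de~la~Llave, SIAM J.~Math.~Anal. {\bf31}, 1235 (2000).
\bibitem{ghl} A.~Gonz\'alez-Enr\'iquez, A.~Haro and R.~de~la~Llave, ``Singularity theory for non-twist KAM tori,'' Mem.~Amer.~Math.~Soc. {\bf227} (2014).
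\bibitem{gaid} D.~Gaidashev, Discrete Contin.~Dyn.~Syst. {\bf13}, 63 (2005).
\bibitem{cgpt} M.J.~Capi\'nski, M.~Gr\"oger, A.~Passeggi and F.A.~Tal, arXiv:2506.06608.
\bibitem{koch} H.~Koch, Discrete Contin.~Dyn.~Syst. {\bf11}, 881 (2004); ``Existence of critical invariant tori,'' Ergod.~Th.~Dyn.~Sys. {\bf28}, 1879 (2008).
\bibitem{ak} G.~Arioli and H.~Koch, Comm.~Math.~Phys. {\bf295}, 415 (2010).
\bibitem{mackay} R.S.~MacKay, Physica D {\bf7}, 283 (1983); {\bf33}, 240 (1988).
\bibitem{shi} M.~Shishikura, ``Bifurcation of parabolic fixed points,'' in {\it The Mandelbrot Set, Theme and Variations} (Cambridge, 2000); H.~Inou and M.~Shishikura, ``The renormalization for parabolic fixed points and their perturbation,'' preprint.
\bibitem{kk} A.~Katok and R.~Krikorian, ``On the accumulation of separatrices by invariant circles,'' arXiv:2109.10137.
\bibitem{nei} A.I.~Neishtadt, J.~Appl.~Math.~Mech. {\bf48}, 133 (1984); G.~Benettin and A.~Giorgilli, J.~Stat.~Phys. {\bf74}, 1117 (1994).
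\bibitem{gel} V.F.~Lazutkin, ``Splitting of separatrices for the Chirikov standard map,'' VINITI preprint (1984); V.G.~Gelfreich, Comm.~Math.~Phys. {\bf201}, 155 (1999).
\bibitem{suris} Yu.B.~Suris, Nonlinearity {\bf7}, 1225 (1994).
\bibitem{gs} V.~Gelfreich and D.~Sauzin, Ann.~Inst.~Fourier {\bf51}, 513 (2001).
\bibitem{simon} L.~Simon, Ann.~of Math. {\bf118}, 525 (1983).
\bibitem{greene} J.M.~Greene, J.~Math.~Phys. {\bf20}, 1183 (1979).
\bibitem{pet} S.~Shinohara and Y.~Aizawa, Prog.~Theor.~Phys. {\bf97}, 379 (1997); E.~Petrisor, Int.~J.~Bif.~Chaos {\bf11}, 497 (2001).
\end{thebibliography}
\end{document}
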